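\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\inp}{inp}
\DeclareMathOperator{\bdn}{bdn}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\RV}{RV}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ch}{char}
\newcommand{\NTP}{\mathrm{NTP}_2}
\newcommand{\Oo}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathfrak M}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Henselian valued fields of burden one}
\author{Claude}
\date{Autonomous unpublished manuscript}

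\begin{document}
\maketitle

\begin{abstract}
We prove that a Henselian valued field of arbitrary characteristic is $\inp$-minimal if and only if it is perfect and bounded and its residue field is $\inp$-minimal. On the way we show that every $\inp$-minimal field is bounded, which answers a question of Chernikov and Simon. It follows that $\mathbb F_p((t^{\mathbb Q}))$ is $\inp$-minimal, and that an $\inp$-minimal Henselian valued field may have defect.
\end{abstract}

\section{Introduction}

Transfer theorems of Ax--Kochen type locate a Henselian valued field in Shelah's classification in terms of its residue field $k$ and its value group $\Gamma$. For NIP and for dp-minimality such theorems are known in all characteristics \cite{AJ,Joh23}. For the larger class of $\NTP$ theories, the equicharacteristic $0$ case is due to Chernikov \cite{Che}, while positive residue characteristic is only partly understood. This paper deals with the most restrictive quantitative form of $\NTP$.

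\begin{defn}
An \emph{$\inp$-pattern} of depth $\kappa$ is an array of formulas $\phi_r(x,a_{r,i})$, with $r<\kappa$ and $i<\omega$, in which each row $r$ is $l_r$-inconsistent for some $l_r<\omega$, and each path $\{\phi_r(x,a_{r,f(r)}):r<\kappa\}$ is consistent. The \emph{burden} $\bdn$ of a structure is the supremum of the depths of patterns in a single variable $x$. The structure is \emph{$\NTP$} if these depths are bounded by a cardinal, and \emph{$\inp$-minimal} if its burden is at most $1$.
\end{defn}

Our starting point is the following theorem, which applies for instance to ultraproducts of the fields $\mathbb Q_p$.

\begin{fact}[Chernikov and Simon \cite{CS}]\label{CS}
A Henselian valued field of equicharacteristic $0$ is $\inp$-minimal provided that $k$ and $\Gamma$ are $\inp$-minimal and $k^\times/(k^\times)^p$ is finite for every prime $p$.
\end{fact}

Touchard \cite{Tou} subsequently proved the formula
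$\bdn(K)=\max_{n\ge0}\bigl(\bdn(k^\times/(k^\times)^n)+\bdn(n\Gamma)\bigr)$
for Henselian fields of equicharacteristic $0$ and for algebraically maximal Kaplansky fields. He also treated unramified fields of mixed characteristic with perfect residue field. To our knowledge, two questions remained. First, his formula shows that the last hypothesis of Fact \ref{CS} is necessary when $\Gamma\ne0$, but it does not decide whether an $\inp$-minimal field can violate that hypothesis, as asked in \cite{CS}. Second, these results do not reach fields such as $\mathbb F_p((t^{\mathbb Q}))$. Anscombe and Boissonneau \cite{AB} recently described the definable sets of this field, leaving open whether it is $\NTP$.

We settle both questions. A field is \emph{bounded} if it has finitely many separable extensions of each degree. Valued fields are considered in the language of valued fields, or equivalently in the $\RV$ language.

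\begin{thm}\label{main}
A Henselian valued field $(K,v)$, of any characteristic, is $\inp$-minimal if and only if $K$ is perfect and bounded and its residue field is $\inp$-minimal.
\end{thm}

Each direction holds in a stronger form.

\begin{thm}\label{bounded}
Every $\inp$-minimal field $K$, possibly with extra structure, is perfect and bounded. In particular $K^\times/(K^\times)^n$ is finite for all $n\geq1$.
\end{thm}

\begin{thm}\label{burden}
If $K$ is perfect and bounded and $v$ is a non-trivial Henselian valuation on $K$ with residue field $k$, then $\bdn(K,v)=\max\{1,\bdn(k)\}$.
\end{thm}

Recall that a Henselian valued field is \emph{tame} if all its finite extensions are tamely ramified \cite{Kuh16}. This is automatic in equicharacteristic $0$.

\begin{cor}\label{tame}
A tame valued field is $\inp$-minimal if and only if $k$ and $\Gamma$ are. Thus the last hypothesis of Fact \ref{CS} can be omitted, and $\mathbb F_q((t^{\mathbb Q}))$ is $\inp$-minimal.
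\end{cor}

\begin{cor}\label{defect}
For every prime $p$ there is a perfect $\inp$-minimal Henselian valued field of characteristic $p$ with a Galois defect extension.
\end{cor}

Conjecture 5.4 of \cite{AB} predicts that a Henselian valued field of positive characteristic is $\NTP$ exactly when it is tame with $\NTP$ residue field. Theorem \ref{burden} proves the ``if'' direction for bounded fields, and Corollary \ref{defect} refutes the ``only if'' direction, even for perfect fields.

The proof has four steps, one for each of the remaining sections. First, we put on any $\inp$-minimal field a valuation whose residue field has few extensions. The use of difference sets there is inspired by Johnson \cite{Joh18} and by Krupi\'nski and Pillay \cite{KP}. Second, we deduce Theorem \ref{bounded}. Third, we prove a relative quantifier elimination for perfect bounded Henselian fields, with defect allowed. It rests on Kuhlmann's structure theory of valued function fields. Earlier elimination results concern tame fields \cite{Kuh16,AB}, or work relative to a thickened residue ring \cite{JK,JKV}. Finally, we use a measure on Galois sections to reduce burden to the $\RV$ sort. For general valuation theory we refer to \cite{EP}.

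\section{Valuations on $\inp$-minimal fields}\label{sec:val}

In this section and the next, $K$ is an infinite $\inp$-minimal field in a language $\mathcal L$. Put $\lambda=2^{|\mathcal L|+\aleph_0}$. We assume that $K$ is $\lambda^+$-saturated, and \emph{few} means at most $\lambda$. If $K$ has few finite extensions then it is bounded, by saturation. Definable means definable with parameters. Every $K^n$ has finite burden, by submultiplicativity \cite{Che}.

\begin{lem}\label{grid}
Let $X_i\subseteq K^n$ $(i<\omega)$ be uniformly definable and pairwise disjoint. For $1\le r\le n$ let $C^r_0\supseteq C^r_1\supseteq\cdots$ be uniformly definable subsets of $K$. Then some $X_i$ misses some box $\prod_r(C^r_{j_r}\setminus C^r_{j_r+1})$.
\end{lem}

By compactness, the same holds for finite configurations that are long enough in terms of the formulas involved.

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Write $C_j=C^1_j$, and call $W\subseteq K$ \emph{wide} if it meets infinitely many of the sets $C_j\setminus C_{j+1}$. Suppose that $W_1,\dots,W_m$ are wide instances of a fixed formula, no two with wide intersection. Choose $j_0<\dots<j_m$ so that the $W_i$ are pairwise disjoint on $C_{j_0}\setminus C_{j_m}$ and each of them meets every $C_{j_l}\setminus C_{j_{l+1}}$. The sets $W_i\cap(C_{j_0}\setminus C_{j_m})$ and $C_{j_l}\setminus C_{j_{l+1}}$ form two rows of length $m$ of an $\inp$-pattern. So $m$ is bounded in terms of the formulas.

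Pairing off repeatedly, we see that any long enough list of wide instances of a formula has $m$ members with wide intersection. By the pigeonhole principle, applied to one index at a time, any large enough $n$-dimensional array of wide instances has an $m\times\dots\times m$ subarray with wide intersection.

If the lemma fails, apply this to the array, indexed by $(i,j_2,\dots,j_n)$, of the projections to the first coordinate of $X_i\cap\bigl(K\times\prod_{r\ge2}(C^r_{j_r}\setminus C^r_{j_r+1})\bigr)$. Take $x_1$ in the intersection of the subarray. The fibres of the $X_i$ over $x_1$, together with subchains of the $C^r$, give a configuration of length $m$ in $K^{n-1}$. As $m$ is arbitrary, this contradicts the inductive hypothesis.
\end{proof}

Call a definable $X\subseteq K$ \emph{thin} if some infinite sequence of translates of $X$ is $l$-inconsistent for some $l$. Write $X\preceq Y$ if finitely many translates of $Y$ cover $X$.

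\begin{lem}\label{thin}
Let $X,Y\subseteq K$ be definable and non-empty.
\begin{enumerate}
\item If $X$ and $Y$ are thin, so is $X-Y$.
\item Either $X\preceq Y-Y$ or $Y\preceq X-X$.
\item If all thin sets are finite, then $K$ is supersimple of SU-rank $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take mutually indiscernible sequences $(a_i)$, $(b_j)$ such that $\{X+a_i\}$ and $\{Y+b_j\}$ are inconsistent. If some $c$ lay in all the sets $X-Y+a_i-b_j$, then $\{X+a_i\}$ and $\{Y+b_j+c\}$ would form a pattern of depth $2$. So this indiscernible array of translates of $X-Y$ is inconsistent. In an $\NTP$ theory, the diagonal of an inconsistent indiscernible array is inconsistent \cite[Proposition 1.7]{BC}.

(2) Otherwise there are $x_i\in X$ with the $x_i+Y$ pairwise disjoint, and $y_j\in Y$ with the $y_j+X$ pairwise disjoint. The points $x_i+y_j$ show that these rows form a pattern.

(3) Let $X,Y$ be infinite. Some $Z=X\cap(Y+c)$ is infinite. Indeed, otherwise these sets have bounded size, and the rows $\{x_i-Y\}$, $\{X-y_j\}$ form a pattern for any distinct $x_i\in X$ and distinct $y_j\in Y$. As $Z$ is not thin, a maximal family of disjoint translates of $Z$ is finite. Hence $K\preceq Z-Z$, and so $K\preceq X-Y$.

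Suppose now that $(X_i)$ is an inconsistent indiscernible sequence of infinite sets. Fix a translation-invariant finitely additive probability measure on $K$. By the above and indiscernibility, the sets $X_i-X_j$ with $i<j$ have measure at least some fixed $\delta>0$. So for each $m$, some $c$ lies in $X_i-X_j$ for at least $\delta m^2$ of the pairs $i<m\le j<2m$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, these pairs contain arbitrarily large complete bipartite graphs as $m$ grows. By compactness, rows of the form $\{X_i\}$ and $\{X_j+c\}$ give a pattern of depth $2$. Thus no infinite definable subset of $K$ divides.
\end{proof}

By (1), finite sums and unions of thin sets are thin. By (2), $K$ is perfect: in characteristic $p$, apply it to the subfield of $p$-th powers and a multiple of that subfield by a non-$p$-th power.

Given a non-empty definable $X$, part (2) and compactness give an $n\geq1$ such that
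\[D_X=\{z: zX\text{ is covered by $n$ translates of }X-X\}\]
contains $z$ or $z^{-1}$ for each $z\ne0$. Any definable set $D\ni0$ with this property generates a valuation ring whose maximal ideal is contained in $D$. This ring is the union of the sets $D_1=D$, $D_{m+1}=(D_m-D_m)\cup D_mD_m$.

\begin{lem}\label{proper}
If $X$ is infinite and thin, then $D=D_X$ generates a proper subring of $K$.
\end{lem}

\begin{proof}
By induction on $m$, there are $r$ and a finite sum $Z$ of copies of $X-X$ such that $r$ translates of $Z$ cover $zX$ for every $z\in D_m$. For distinct $x_0,\dots,x_r\in X$ we get $D_m\subseteq\bigcup_{i\ne j}(x_i-x_j)^{-1}(Z-Z)$, which is thin. So $D_m\neq K$ for all $m$, and we conclude by saturation.
\end{proof}

\begin{defn}
A valuation ring $(\Oo,\m)$ of $K$ is \emph{approximable} if for each non-zero $t\in\m$ there are a definable set $Y$ and $\nu<\omega$ with $\Oo\subseteq Y\subseteq t^{-\nu}\Oo$.
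\end{defn}

The ring generated by a set $D$ as above is approximable: take $Y=t^{-1}D$.

\begin{prop}\label{minimal}
$K$ has an approximable valuation ring whose residue field is perfect and has few finite extensions.
\end{prop}

\begin{proof}
The trivial valuation ring is approximable. So is the intersection $\Oo$ of a chain of approximable rings $\Oo_\alpha$: any $t\in\m$ lies in some $\m_\alpha$, and then $\Oo_\alpha\subseteq t^{-1}\Oo$. Let $\Oo$ be a minimal approximable ring. We may assume that its residue field $k$ is infinite and not algebraically closed.

Take a monic $f\in\Oo[x]$ of degree at least $2$ with irreducible reduction. The set $X=\{1/f(x):x\in K\}$ lies in $\Oo$ and has infinitely many residues. If $z\in D=D_X$, then $z(x-x')\in\Oo$ for some $x,x'\in X$ with distinct residues, so $z\in\Oo$. By minimality $D$ generates $\Oo$. Let $\bar D_m$ be the image of $D_m$ in $k$, and $\bar D=\bar D_1$.

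\step{Case 1:} $\bar D_m=k$ for some $m$.
Then $\Oo=D_{m+1}$ is definable, so $k$ with its induced structure is $\inp$-minimal. If $k$ had an infinite thin set, Lemma \ref{proper} would give a definable subset of $k$ whose preimage generates a smaller approximable ring. Hence $k$ has SU-rank $1$, and is perfect and bounded by \cite{PP}.

\step{Case 2:} $\bar D_m\neq k$ for all $m$.
Take $s\notin\bar D_3$. Then $\bar D_2\subseteq s\bar D$, since $d/s\notin\bar D$ implies $s\in d\bar D$. So the sets $E_j=s^j\bar D$, $j\in\mathbb Z$, increase and satisfy $E_iE_j\subseteq E_{i+j+1}$ and $E_j-E_j\subseteq E_{j+1}$. Their union is $k$. Their intersection is a proper ideal, hence $0$.

For $z\ne0$ let $\ell(z)=\min\{j:z\in E_j\}$. We have $\ell(zz')\le\ell(z)+\ell(z')+1$. Also $\ell(z^{-1})\le1-\ell(z)$, because $z\notin E_j$ implies $s^j/z\in\bar D$. Hence $|\ell(zz')-\ell(z)-\ell(z')|\le2$, and $h(z)=\lim_n\ell(z^n)/n$ is a homomorphism at bounded distance from $\ell$. It satisfies $h(s)=1$ and $h(z+z')\le\max\{h(z),h(z')\}+O(1)$. Therefore a positive power of $e^h$ is a non-trivial absolute value on $k$, for which $\bar D$ is a neighbourhood of $0$ and $\bar D_2$ is bounded.

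If this absolute value is archimedean, then $k$ embeds in $\mathbb C$ and we are done. Otherwise the preimage $\Oo'\subsetneq\Oo$ of its valuation ring is approximable. For $t\in\m$ use $Y=t^{-1}D$, and for $t\in\m'\setminus\m$ use $Y=t^{-n}D_2$ with $n$ large. This contradicts minimality.
\end{proof}

\section{Boundedness of $\inp$-minimal fields}\label{sec:bdd}

Let $v$ be the valuation given by Proposition \ref{minimal}, with ring $\Oo$ and residue field $k$. If $v$ is trivial then $K$ is bounded, so we assume that it is not. We will use the following observation. If $\Oo\subseteq Y\subseteq t^{-\nu}\Oo$ and $v(b)>\nu v(t)$, then the sets $b^jY$ decrease, and
\begin{equation}\label{annulus}
0\le v(a)<v(b)-\nu v(t)\quad\Longrightarrow\quad ab^j\in b^jY\setminus b^{j+1}Y .
\end{equation}

\begin{lem}\label{powers}
$K^\times/(K^\times)^n$ is finite for every $n\ge1$.
\end{lem}

\begin{proof}
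Fix $t$ and $Y$ as above. Finitely many classes have representatives $a_i\in\Oo$. If $b$ is an $n$-th power of large value, each of these classes meets each $b^jY\setminus b^{j+1}Y$ by \eqref{annulus}. Apply Lemma \ref{grid} in dimension $1$.
\end{proof}

The next two lemmas control extensions of degree $\ch k$. In any valued field $E$ we write $\RV=E^\times/(1+\m)$, with quotient map $\rv$.

\begin{lem}\label{mixed}
Let $(E,u)$ be a valued field of characteristic $(0,p)$ with $E^\times/(E^\times)^p$ finite, and let $\Delta$ be the convex subgroup generated by $u(p)$. Then either the interval $(0,u(p)]$ and the residue field are both finite, or $\Delta$ is $p$-divisible and the residue field is perfect.
\end{lem}

\begin{proof}
Let $y,y'$ have values in $(0,u(p)]$, with $\rv(y)\ne\rv(y')$. If $(1+y)/(1+y')=(1+z)^p$, then $z\in\m$ and $\rv(y-y')=\rv(z)^p$. Two things follow. First, only finitely many $\gamma\in(0,u(p)]$ are values of non-$p$-th powers in $\RV$. Second, if some $\gamma\in(0,u(p)]$ is not divisible by $p$, the residue field is finite.

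If $\Delta$ has a least positive element, looking at its multiples gives the first alternative. Otherwise there is no such $\gamma$ at all, since multiplying by $p$-th powers of small value would produce infinitely many. This gives the second alternative.
\end{proof}

Part (1) below is due to Chernikov, Kaplan and Simon \cite{CKS}. Part (2) adapts Boissonneau's method of lifting Artin--Schreier patterns \cite{Boi}. Put $\wp(x)=x^p-x$.

\begin{lem}\label{wild}
Suppose $\ch k=p>0$, and let $E/K$ be finite.
\begin{enumerate}
\item If $\ch K=p$, then $E/\wp(E)$ is finite.
\item Suppose that $\ch K=0$ and that $E$ contains a primitive $p$-th root of unity $\zeta$. Let $w$ be the coarsest coarsening of $v$ of residue characteristic $p$, and $A$ the integral closure of $\Oo_w$ in $E$. Then $A^\times$ has finite image in $Q=E^\times/(E^\times)^p(1+p^3A)$.
\end{enumerate}
\end{lem}

\begin{proof}
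Let $\ell$ be a perfect field of characteristic $p$, and let $b_1,\dots,b_n\in\ell$ be linearly independent over $\mathbb F_p$. For any $c_r\in\ell$, the equations $b_rx-c_r=\wp(y_r)$ define a torsor under a smooth unipotent group, which is connected by Artin--Schreier theory. So they have a solution in $\ell$. If $\ell/\wp(\ell)$ is infinite, the conditions $b_rx\in c+\wp(\ell)$ therefore give patterns of every finite depth. As $E$ has finite burden, this proves (1).

For (2), since $p\Oo_w\subseteq\Oo$, there is a definable $Y$ with $\Oo_w\subseteq Y\subseteq p^{-\nu}\Oo_w$ for some $\nu$. Let $Y'$ consist of the elements of $E$ whose characteristic polynomial over $K$ has coefficients in $Y$. Then $A\subseteq Y'\subseteq p^{-\nu}A$. Newton's method gives $1+p^3A\subseteq(E^\times)^p(1+p^eA)$ for all $e$. So $(E^\times)^p(1+p^3A)=(E^\times)^p(1+p^{\nu+3}Y')$ is definable.

Let $w_\q$ be the extensions of $w$ to $E$, with residue fields $\ell_\q$, and let $J$ be the Jacobson radical of $A$. The convex subgroup generated by $w_\q(p)$ is archimedean, and we embed it in $\mathbb R$ with $w_\q(p)=1$. By Lemmas \ref{powers} and \ref{mixed}, either $A/p^3A$ is finite and we are done, or these subgroups are $p$-divisible and the $\ell_\q$ are perfect. In the latter case $A^\times=(A^\times)^p(1+J)$.

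For real $\gamma>0$, the ideal $A_\gamma=\{z:w_\q(z)\ge\gamma\text{ for all }\q\}$ is defined by the formulas $z^n\in p^{\lfloor n\gamma\rfloor}Y'$, $n\ge1$. Given $a\in1+J$, the set of $\gamma$ with $a\in(E^\times)^p(1+A_\gamma)$ is thus non-empty and, by saturation, closed under suprema. If it contains some $\gamma<p/(p-1)$, it contains a larger number. Indeed, for $z\in A_\gamma$ the Chinese remainder theorem gives $y\in A_{\gamma/p}$ with $w_\q(y^p-z)>\gamma$ for all $\q$, while $(1+y)^p\equiv1+y^p$ modulo $A_{1+\gamma/p}$.

Put $\pi=\zeta-1$. We have shown that the image of $A^\times$ in $Q$ is $\theta(A)$, where $\theta(x)$ is the class of $1+\pi^px$. Now $(1+\pi y)^p\equiv1+\pi^p\wp(y)$ modulo $\pi^pJ$. By Hensel's lemma modulo $p^3$, the map $\theta$ induces an injective homomorphism $\prod_\q\ell_\q/\wp(\ell_\q)\to Q$. If one factor were infinite, lifting the patterns of the first paragraph would give patterns of every finite depth in $E$, with formulas ``$1+\pi^pb_rx$ has class $\theta(c)$''.
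\end{proof}

\begin{lem}\label{split}
Let $(N,v)$ be a valued field with divisible value group and algebraically closed residue field, let $N^h$ be a Henselization, and let $d\ge2$. Assume that:
\begin{enumerate}
\item[(a)] $N$ has no separable extension of degree strictly between $1$ and $d$;
\item[(b)] if $d$ is the residue characteristic, every cyclic extension of $N$ of degree $d$ lies in $N^h$.
\end{enumerate}
Then every separable polynomial of degree $d$ over $N$ splits in $N^h$.
\end{lem}

\begin{proof}
Choose a counterexample $(N,v,f)$ whose splitting field $L$ has Galois group $G$ of least order. By (a), $f$ is irreducible and $G$ has no proper subgroup of index less than $d$. So $G$ acts primitively on the roots.

Suppose that the residue characteristic is $p>0$ and that $G$ has a non-trivial normal $p$-subgroup. A minimal one, $V$, is abelian, regular and self-centralizing. The orbits of $G$ on $V\setminus\{1\}$ have size less than $d$, so they are trivial and $G=V$. By primitivity $|G|=p=d$, contradicting (b). So there is no such subgroup.

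The $G$-conjugates of the valuation ring of $L$ generate a $G$-invariant valuation ring, say of $u$. Since the value group is divisible, the inertia group of $u$ equals its ramification group. It is normal, so it is trivial. Thus the residue extension $Lu/Nu$ is Galois with group $G$, and the decomposition group of $v$ is unchanged on passing to it. Condition (a) passes to $Nu$ by lifting polynomials. So does (b), by lifting Kummer or Artin--Schreier equations; here $N$ contains the $d$-th roots of unity by (a). We may therefore assume that $u$ is trivial.

Now $v$ is non-trivial, and its conjugates induce at least two topologies on $L$. Let $Z\ne N$ be the fixed field of the stabilizer of the $v$-topology. Using the approximation theorem and taking a norm, we find $e\in Z$ as close as we like to $1$ in this topology and to $0$ in the others. For $z\in Z$, the trace $\operatorname{Tr}_{Z/N}(ze)$ is then close to $z$. So the closure $N^c$ of $N$ in its separable closure satisfies $Z\subseteq N^c\subseteq N^h$. By continuity of roots, $N^c$ satisfies (a) and (b). It is a counterexample with a smaller group, a contradiction.
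\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
We already know that $K$ is perfect.

\step{Step 1:} A Galois extension with few finite subextensions.
By a L\"owenheim--Skolem chain, choose $M\prec K$ of size $\lambda$ with the following properties. It contains the coefficients of lifts of polynomials defining all finite extensions of $k$. For every finite subextension $E$ of $N=KM^{\rm alg}$ to which Lemma \ref{wild} applies, the finite group in that lemma has representatives in $M^{\rm alg}$.

Consider any extension of $v$ to $N$. Its residue field is algebraically closed, and its value group is divisible by Lemma \ref{powers}. If $\ch k=p$, every cyclic extension of $N$ of degree $p$ lies in $N^h$. This is clear if $\ch K=p$, since then $\wp(N)=N$. If $\ch K=0$, the extension is generated by a $p$-th root of a unit $a$, lying in some $E$ as in Lemma \ref{wild}(2). By the Chinese remainder theorem, $a\in A^\times(1+p^3\Oo_\q)$ for the relevant $\q$. Hence $a\in(N^\times)^p(1+p^3\Oo_\q)$, and $a$ is a $p$-th power in $N^h$.

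If $N$ is algebraically closed, then $K$ has few finite extensions and we are done. Suppose not, and let $d$ be the least degree of a proper extension of $N$.

\step{Step 2:} Many totally split extensions.
For some finite $M'/M$, the field $E_0=KM'$ has an extension of degree $d$ not contained in $N$. Since $M'\prec E_0$, it has infinitely many extensions of degree $d$, and so at least $\lambda^+$ of them. Few of these embed in $N$, and the others keep degree $d$ over $N$.

Let $L$ be one of the latter. By Lemma \ref{split}, its defining polynomial and all $K$-conjugates of that polynomial split in $N^h$. So there is a finite Galois extension $E/K$, with $E_0\subseteq E\subseteq N$, such that every extension of $v$ to $E$ splits totally in $LE$. We may assume that $E$ contains a root of unity $\zeta$ of prime order greater than $d$ and different from $\ch k$. There are few choices for $E$, and $L\mapsto LE$ is finite-to-one. So a single $E$ has $\lambda^+$ pairwise non-isomorphic extensions $L_i$ of degree $d$ that are totally split above $v$.

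\step{Step 3:} A forbidden configuration.
Let $A$ now be the integral closure of $\Oo$ in $E$, and let $g=\prod_{j<d}(x-\zeta^j)$. By the Chinese remainder theorem, $L_i$ has a generator $\theta_i$ whose minimal polynomial $f_i\in A[x]$ is congruent to $g$ modulo the Jacobson radical. Choose a non-zero $t_i\in\m$ such that the coefficients of $f_i-g$ are nilpotent modulo $t_iA$, and a definable $Y_i$ with $\Oo\subseteq Y_i\subseteq t_i^{-\nu_i}\Oo$. Passing to an infinite subfamily, we assume that $\nu_i=\nu$ is constant and that the $Y_i$ are uniformly definable. Let $X_i\subseteq E^d$ be the set of minimal polynomials of generators of $L_i$. These sets are uniformly definable and pairwise disjoint.

Fix finitely many indices $i$. Let $t$ be the $t_i$ of least value among them, and $Y$ the corresponding set. Choose a finite $\Oo$-subalgebra $R\subseteq A$ spanning $E$ that contains $\zeta$, the inverses of the $\zeta^j-\zeta^l$ for $j<l<d$, and the coefficients of these $f_i$. Take it large enough that the coefficients of $f_i-g$ are nilpotent modulo $tR$.

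We claim that if $h$ is monic of degree $d$ and $h\equiv g$ modulo $tR$, then for every $e\geq1$ some member of $X_i$ is congruent to $h$ modulo $t^eR$. Indeed, by Hensel's lemma both $f_i$ and $h$ split over $R/t^eR$, with roots lifting the $\zeta^j$. By interpolation, some $P\in R[x]$ sends the roots of $f_i$ to those of $h$ modulo $t^e$. The characteristic polynomial of $P(\theta_i)$ is then congruent to $h$. Its discriminant is non-zero, so it belongs to $X_i$.

As $R$ is a free $\Oo$-module, a basis identifies $R^d\subseteq E^d$ with $\Oo^n\subseteq K^n$, where $n=d[E:K]$. Put $b=t^{\nu+1}$. By the claim, for any $j_1,\dots,j_n\ge1$ the set $X_i-g$ contains a point whose coordinates have values $j_rv(b)$. By \eqref{annulus}, it meets every box formed from the chain $(b^jY)_{j\geq1}$. The formulas involved do not depend on the chosen finite set of indices, so this contradicts Lemma \ref{grid}.
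\end{proof}

\section{Relative quantifier elimination for bounded fields}\label{sec:qe}

\noindent\textbf{Assumptions.} In this section $(K,v)$ is a monster model such that:
\begin{itemize}
\item $K$ is Henselian, perfect and bounded;
\item the residue field $k$ is perfect of characteristic $p>0$;
\item the value group $\Gamma$ is non-trivial and $p$-divisible.
\end{itemize}

Let $\Omega$ be the algebraic closure of $K$, with valuation ring $(\Oo,\m)$, and let $G=\Gal(\Omega/K)$. A bar denotes algebraic closure. Fix a small $M\prec K$. By boundedness, $G=\Gal(\bar M/M)$ and $K^\times=M^\times(K^\times)^n$ for all $n$.

Call a small subfield $A\supseteq M$ \emph{closed} if it is relatively algebraically closed in $K$. Then $\bar A=A\otimes_M\bar M$ and $\Gamma_{\bar A}=\Gamma_A+\Gamma_{\bar M}$. Moreover $k_A$ is perfect and $k_{\bar A}=k_A\otimes_{k_M}k_{\bar M}$, because $M$ and $K$, and therefore $A$, have the same inertia subgroup in $G$.

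The letter $w$ ranges over the coarsenings of $v$ on $\Omega$, including $v$ and the trivial valuation. Let
\[R_w=\{\sigma\in G:\sigma y/y\in1+\m_w\text{ for all }y\in\Omega^\times\}\]
be the ramification group. It is a normal pro-$p$ subgroup of $G$, and is trivial if $w$ has residue characteristic $0$. For $L/K$ finite Galois and $\sigma\in\Gal(L/K)$, let $I_\sigma$ be the ideal of $\Oo_L$ generated by the elements $\sigma y/y-1$, $y\in L^\times$. The image of $R_w$ in $\Gal(L/K)$ is $\{\sigma:I_\sigma\subseteq\m_w\}$.

Part (1) of the next lemma says that the defect is independent, in the terminology of \cite{KR}.

\begin{lem}\label{prime}
\begin{enumerate}
\item Each $I_\sigma$ satisfies $I_\sigma=I_\sigma^2$. In particular it is $\Oo_L$ or a prime ideal.
\item For every $w$ we have $\cd_p(G/R_w)\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $I=I_\sigma$ is proper and non-zero. The finite group $L^\times/(L^\times)^p$ has representatives $1+z_i$ with $z_i\in\m_L$. We have $\sigma(1+z)/(1+z)-1\in zI$ for $z\in\m_L$, and $\sigma y^p/y^p-1\in I^p+pI$ for $y\in L^\times$. So $I=I_0+I^p+pI$, where $I_0$ is principal and contained in $zI$ for some $z\in\m_L$. Ideals form a chain and $I\ne I_0$, so $I=I^p$ or $I=pI$. The latter is impossible in characteristic $p$. In characteristic $0$ it would put $\sigma$ in the ramification group of a coarsening of residue characteristic $0$. Hence $I=I^p$.

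(2) If $w$ has residue characteristic $p$, then $G/R_w$ is an extension of the absolute Galois group of a field of characteristic $p$ by a group of order prime to $p$. So $\cd_p\le1$ \cite[II.2.2]{Ser}. For the remaining $w$, it suffices to show that $R_u=1$ for the coarsest $u$ of residue characteristic $p$. If $\sigma\ne1$ and $I_\sigma\subseteq\m_u$, then (1) forces $I_\sigma$ to be the radical of $p\Oo_L$. By saturation this radical is not definable, whereas $I_\sigma$ is.
\end{proof}

We need a quantitative form of the independence of characters. Let $H\le\Gal(L/K)$, let $b_\sigma\in\Oo$ for $\sigma\in H$ with $b_1$ a unit, and let $y_\sigma\in L^\times$ for $\sigma\neq1$. Then some $c\in L^\times$ satisfies
\begin{equation}\label{dedekind}
v\Bigl(\sum_{\sigma\in H}b_\sigma\,\sigma c/c\Bigr)\le\sum_{\sigma\ne1}v(\sigma y_\sigma/y_\sigma-1).
\end{equation}
To see this, call the sum on the left $F(c)$, and apply successively the operators $F(c)\mapsto F(y_\sigma c)-(\sigma y_\sigma/y_\sigma)F(c)$. The result is $b_1\prod_{\sigma\neq1}(1-\sigma y_\sigma/y_\sigma)$, which is therefore an $\Oo$-linear combination of values of $F$.

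\begin{lem}\label{average}
Let $G$ act semilinearly on an $\Omega$-vector space, and let $\Lambda$ be a $G$-stable $\Oo$-submodule. Let $T$ be a vector with open stabilizer such that
\begin{equation}\label{near}
\sigma T-T\in\m_w\Lambda\quad\text{for all $w$ and all }\sigma\in R_w .
\end{equation}
Then some vector in $T+\m\Lambda$ has open stabilizer containing $R_v$.
\end{lem}

\begin{proof}
Let $L/K$ be finite Galois with $\Gal(\Omega/L)$ fixing $T$. We use induction on the order of the image of $R_v$ in $\Gal(L/K)$. If this image is non-trivial, Lemma \ref{prime} gives a coarsest $w$ for which $R_w$ has non-trivial image $H$, and $I_\sigma=\m_w\cap L$ for $1\ne\sigma\in H$. Choose a non-zero $\varepsilon\in\m_w$ with $\sigma T-T\in\varepsilon^2\Lambda$ for all $\sigma\in H$.

As the $I_\sigma$ are idempotent, \eqref{dedekind} gives, after rescaling, an element $c\in L$ with $\sum_{\sigma\in H}\sigma c=1$ and $v(c)\ge-v(\varepsilon)$. The vector $T'=\sum_{\sigma\in H}\sigma(cT)$ is fixed by $\Gal(\Omega/L^H)$ and lies in $T+\varepsilon\Lambda$. It satisfies \eqref{near} for valuations finer than $w$ because $\varepsilon\in\m_w$, and for the others because their ramification groups fix it. Apply the inductive hypothesis to $T'$ and $L^H$.
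\end{proof}

Let $\HH$ be the Henselization of $\Oo[T]$ at the ideal $(\m,T)$, with maximal ideal $\MM$, and put $\Omega\HH=\Omega\otimes_\Oo\HH$. Elements of $\HH$ have derivatives and Taylor expansions, and any element of $\MM$ can be substituted for $T$. The ring $\HH/\m\HH$ is a discrete valuation ring. A \emph{coordinate} is an element of $\MM$ mapping to a uniformizer. Substituting a coordinate for $T$ is an automorphism of $\HH$. We define $\HH_{\bar A}$ in the same way over $\bar A$.

\begin{fact}[Weierstrass preparation]\label{weier}
Every non-zero $g\in\HH$ has the form $ce\prod_{i=1}^n(T-t_i)$, with $c\in\Oo$, $e\in\HH^\times$ and $t_i\in\m$. The same holds in $\HH_{\bar A}$.
\end{fact}

\begin{proof}
We recall the argument. The element $g$ lies in a local ring $B$ of an \'etale $\Oo[T]$-algebra. The ring $B_{\m B}$ is unramified over the Gauss valuation ring, so $sg=cr$ with $c\in\Oo$ and $r,s\in B\setminus\m B$. For any $s\notin\m B$, the quotient $B/sB$ is flat over $\Oo$ \cite[11.3.7]{EGA}. Hence $s$ divides $r$, and $g=cg_1$ with $g_1\notin\m B$. Now $B/g_1B$ is flat and quasi-finite over the Henselian ring $\Oo$, so it is finite and free, and it is generated by $T$. The characteristic polynomial of $T$ on it is a unit multiple of $g_1$.
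\end{proof}

\begin{defn}
An \emph{admissible extension} of a closed subfield $A$ is an algebraically closed valued field $\Phi$ of transcendence degree $1$ over $\bar A$, with the following data.
\begin{enumerate}
\item A continuous action of $G$ by valued field automorphisms, extending the action on $\bar A$.
\item An equivariant embedding $\RV(\Phi)\to\RV(\Omega)$ over $\RV(\bar A)$, respecting residue field addition and the order on value groups. We treat it as an inclusion, so each $w$ is defined on $\Phi$.
\end{enumerate}
We require that $w(\sigma y/y-1)>0$ for all $w$, all $\sigma\in R_w$ and all $y\in\Phi^\times$.

A \emph{realization} of a $G$-stable set $S\subseteq\Phi^\times$ is an equivariant $\bar A$-algebra homomorphism $\bar A[S]\to\Omega$ preserving $\rv$ on $S$. A realization of $\Phi$ means a realization of $\Phi^\times$.
\end{defn}

For example, $\overline{A(x)}$ is admissible for every $x\in K\setminus A$. The next proposition produces a $K$-rational disc of realizations. The use of traces to descend a coordinate goes back, in the tame case, to Kuhlmann and Vlahu \cite{KV}.

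\begin{prop}\label{disc}
Let $\Phi$ be admissible over $A$, and let $S\subseteq\Phi^\times$ be finite, $G$-stable and not contained in $\bar A$. There are
\begin{enumerate}
\item a semilinear action of $G$ on $\HH$;
\item an equivariant $\bar A$-algebra embedding $j:\bar A[S]\to\Omega\HH$ such that, for each $f\in S$, we have $j(f)\in c_f(1+\MM)$ for some $c_f\in\Omega^\times$ with $\rv(c_f)=\rv(f)$;
\item a $G$-invariant element $y=cT'$, where $c\in\Omega^\times$ and $T'$ is a coordinate.
\end{enumerate}
Consequently, for each $t\in K\cap c\m$, evaluation at $y=t$ gives a realization of $S$.
\end{prop}

\begin{proof}
Let $F=\bar A(S)$, with Henselization $F^h\subseteq\Phi$. We first obtain (1) and (2) in such a way that $T$ has open stabilizer and satisfies \eqref{near} with $\Lambda=\HH$.

\step{Case 1:} $F/\bar A$ is not immediate.
Choose $z\in F$ such that either $v(z)$ generates $\Gamma_F/\Gamma_{\bar A}\cong\mathbb Z$, or $z$ is a unit whose residue is a separating transcendental of $k_F/k_{\bar A}$. By the generalized stability theorem \cite{Kuh10}, $\bar A(z)$ is defectless. So $F^h/\bar A(z)^h$ is unramified.

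Take $z_0\in\Omega$ with $\rv(z_0)=\rv(z)$, and set $j(z)=z_0(1+T)$. For $a\in\bar A$ we have $\rv(z_0-a)=\rv(z-a)$ and $j(z-a)\in(z_0-a)(1+T\HH)$. So $j$ gives a local homomorphism $\Oo_{\bar A(z)}\to\HH$. As $\HH$ is Henselian, this extends uniquely to a local homomorphism $\Oo_F\to\HH$ inducing the given inclusion of residue fields. The resulting map $j:F\to\Omega\HH$ has the form required in (2), for every $f\in F^\times$.

Let $\sigma\in G$ act on $\HH$ through its action on $\Oo$ and by $\sigma T=j(\sigma z)/\sigma z_0-1\in\MM$. The maps $\sigma j$ and $j\sigma$ agree on $\bar A(z)$ and on residue fields, so they are equal. It follows that we have an action, and that $T$ has open stabilizer. For $\sigma\in R_w$, both $j(\sigma z/z)$ and $\sigma z_0/z_0$ lie in $1+\m_w\HH$. This gives \eqref{near}.

\step{Case 2:} $F/\bar A$ is immediate.
By Henselian rationality \cite{Kuh19}, $F^h=\bar A(z)^h$ for some $z$. A \emph{$z$-disc} is a pair $D=(a,b)\in\bar A\times\bar A^\times$ with $v(z-a)>v(b)$. Put $T_D=(z-a)/b$. Substitution of $T_D$ identifies $\HH_{\bar A}$ with a subring $\HH_D$ of $\Oo_{F^h}$. These rings increase with $v(b)$, that is, as $D$ shrinks. Each $z-a'$ with $a'\in\bar A$ is eventually a constant times a unit of $\HH_D$. So their union is a Henselian local ring containing $\Oo_{\bar A(z)}$, and therefore equals $\Oo_{F^h}$. For small $D$, each $f\in S$ is thus a constant times an element of $\HH_D$ with residue $1$.

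We show that $\HH_D$ is $G$-stable for small $D$. Let $z'=\sigma z$ be one of the finitely many conjugates of $z$; it too satisfies $F^h=\bar A(z')^h$. Choose a $z$-disc $D_1$, a $z'$-disc $D_2$ and a $z$-disc $D_3=(a_3,b_3)$ such that $T_{D_1}=\tilde g(T_{D_2})$ and $T_{D_2}=g(T_{D_3})$ with $g,\tilde g\in\HH_{\bar A}$. Then $\tilde g\circ g$ is affine and non-constant, so $g-g(0)$ has exactly one zero, and this zero is simple. By Fact \ref{weier}, $g-g(0)$ is a constant times a coordinate. Taylor expansion on any smaller disc $D=(a,b)$ gives
\[z'=a'+b'(T_D+T_D^2r),\qquad a',b'\in\bar A,\quad r\in(b/b_3)\HH_D .\]
Hence $v(b'/b)=v(dz'/dz)$. By the chain rule, $\sigma\mapsto v(d\sigma z/dz)$ is a homomorphism with finite image, so it vanishes. Therefore
\[\sigma T_D=c_0+c_1(T_D+T_D^2r),\qquad v(c_1)=0,\quad v(c_0)>0 .\]
This is a coordinate, so $\sigma\HH_D=\HH_D$. Identify $\HH_D$ with $\HH_{\bar A}\subseteq\HH$ and extend the action semilinearly. This gives (1) and (2).

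It remains to arrange \eqref{near}. We first claim that for small $D$ we have $r\in\m_w\HH$ whenever $z'\in R_wz$. If $z'=z$ then $r=0$. Otherwise, by Lemma \ref{prime}, there is a coarsest $w$ with $z'\in R_wz$, and it suffices to treat that one.
\begin{itemize}
\item If $\{w(z-a):a\in\bar A\}$ has no maximum, then $b/b_3\in\m_w$ for small $D$.
\item If it has a maximum, then for small $D$ every $T_D-t$ with $t\in\m_{\bar A}$ is a $w$-unit. By Fact \ref{weier}, every element of $\HH_D$ of positive $w$-value then lies in $\m_w\HH$. By admissibility this applies to $\sigma T_D-T_D$, where $\sigma\in R_w$ and $\sigma z=z'$. So $r\in\m_w\HH$.
\end{itemize}
Now for any $w$ and $1\neq\sigma\in R_w$ we have $\sigma T\equiv c_0+c_1T$ modulo $\m_w\HH$. The element $\sigma$ acts trivially on $\Oo/\m_w$, which is a domain of characteristic $p$, and some $\sigma^{p^n}$ fixes $T$. So $c_1\equiv1$ modulo $\m_w$. Since $w(\sigma T_D-T_D)>0$, also $c_0\in\m_w$. This proves \eqref{near}.

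\step{The invariant coordinate.}
In both cases, Lemma \ref{average} gives a coordinate $T_1$ fixed by $\Gal(\Omega/L)$, where $L/K$ is finite Galois and $I_\sigma=\Oo_L$ for all $1\neq\sigma\in\Gal(L/K)$. Let $b_\sigma$ be the linear Taylor coefficient of $\sigma T_1$ with respect to $T_1$. By \eqref{dedekind}, there is $c\in L^\times$ such that $\sum_\sigma b_\sigma\sigma c/c$ is a unit. Then $y=\sum_\sigma\sigma(cT_1)$ is invariant and $y/c$ is a coordinate. Finally, evaluation at $y=t$ commutes with $G$ when $t\in K$.
\end{proof}

By Galois descent, $\Phi=\Phi^G\otimes_M\bar M$. So a realization of $\Phi$ amounts to a map $\Phi^G\to K$ satisfying a small set of first-order conditions. By Proposition \ref{disc} and saturation, \emph{every admissible extension has a realization}.

Let $\RV^+$ be the exact sequence $1\to k^\times\to\RV(K)\to\Gamma\to0$ with the following structure: the field structure on $k$, the order on $\Gamma$, predicates for the convex subgroups of $\Gamma$ corresponding to the prime ideals $I_\sigma$, and constants for $\RV(M)$. All of this is definable over $M$.

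\begin{thm}\label{qe}
Let $f:A\to A'$ be an isomorphism of valued fields over $M$ between closed subfields. Let $h$ be an automorphism of $\RV^+$ extending the map induced by $f$. Then $f\cup h$ is elementary. In particular $\RV(K)$ is stably embedded, with induced structure $\RV^+$.
\end{thm}

\begin{proof}
The group $\RV(\Omega)$ is generated by $\RV(K)$, $\RV(\bar M)$ and the non-zero elements of $k\otimes_{k_M}k_{\bar M}$. So $h$ extends to an equivariant automorphism $\bar h$ of $\RV(\Omega)$ fixing $\RV(\bar M)$. This is well defined because $\Gamma\cap\Gamma_{\bar M}=\Gamma_M$. The map $f\otimes\mathrm{id}:\bar A\to\bar A'$ induces $\bar h$ on $\RV(\bar A)$.

Given $x\in K\setminus A$, view $\Phi=\overline{A(x)}$ as an extension of $\bar A'$ by means of $f\otimes\mathrm{id}$ and $\bar h$. It is admissible. Indeed, if $\sigma\in R_w$ and $y$ lies in a finite Galois extension $L$ of $K$, then $\sigma y/y-1\in I_{\sigma|L}\subseteq\m_w$, and $\bar h$ preserves the set of values of $I_{\sigma|L}$. A realization of $\Phi$ restricts to an isomorphism of closed subfields that extends $f$, is defined at $x$, and is compatible with $h$. By symmetry, the maps $f$ compatible with $h$ form a back-and-forth system.
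\end{proof}

\begin{cor}\label{finite}
Let $\Phi$ be admissible over $A$, and let $x\in\Phi^G\setminus A$. The type of $\iota(x)$ over $A$ is the same for all realizations $\iota$ of $\Phi$. For each formula in this type there is a finite $G$-stable $S\ni x$ such that every realization of $S$ sends $x$ to a solution of the formula.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{qe} with $h=\mathrm{id}$. The second follows from the first by saturation.
\end{proof}

\section{Reduction from $K$ to $\RV$}\label{sec:rv}

We keep the assumptions of Section \ref{sec:qe}. An \emph{open ball} is a set $\{x\in\Omega:v(x-\beta)>\varepsilon\}$ with $\beta\in K$ and $\varepsilon\in\Gamma_\Omega$. A definable set need not be constant on the open balls avoiding a finite set. We show that it is nevertheless large in each such ball that it meets.

\begin{lem}\label{prepare}
For each definable $X\subseteq K$ there are a finite non-empty $G$-stable set $Z\subseteq\Omega$ and $e<\omega$ with the following property. If $x\in X\setminus Z$, then for all but at most $e$ values $\delta\in\Gamma$ with $\delta>\max_{\alpha\in Z}v(x-\alpha)$, every $\xi\in\RV(K)$ of value $\delta$ equals $\rv(x'-x)$ for some $x'\in X$.
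\end{lem}

We say that $Z$ \emph{prepares} $X$. For fixed $e$ this is a first-order condition.

\begin{proof}
Let $X$ be defined over a small model $A\supseteq M$. By compactness, it suffices to show that for $x\in X\setminus A$ only finitely many exceptional $\delta$ exceed all $v(x-\alpha)$, $\alpha\in\bar A$.

Take $S$ from Corollary \ref{finite} for $\Phi=\overline{A(x)}$ and the formula defining $X$, and apply Proposition \ref{disc}. In Case 1 choose $z_0=z$. The inclusion $\bar A[S]\subseteq\Omega$ is then given by an equivariant evaluation, at $T=0$ in Case 1 and at $T=T_D$ in Case 2. After translating $y$ by an element of $K$, this is evaluation at $y=0$. Write $g=j(x)$ as a function of $y\in c\m$. Then $g(0)=x$ and $g(K\cap c\m)\subseteq X$. The Taylor coefficients $g_n$ of $g$ lie in $K$, since $g$ and $y$ are invariant.

By Fact \ref{weier}, $g-x$ is a constant $c'$ times a unit times $\prod_i((y-t_i)/c)$, with $t_i\in c\m$. So if $\gamma=v(t)>v(c)$ differs from all the $v(t_i)$, then
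\begin{equation}\label{slope}
\rv(g(t)-x)=\rv(g_n)\rv(t)^n,\qquad n=\#\{i:v(t_i)>\gamma\}\geq 1.
\end{equation}
The corresponding value $\pi(\gamma)=v(g_n)+n\gamma$ extends to an increasing piecewise linear bijection $(v(c),\infty)\to(v(c'),\infty)$ of intervals in $\Gamma_\Omega$.

\step{Claim 1.} $v(c')\le v(x-\alpha)$ for some $\alpha\in\bar A$.

In Case 2, let $\alpha$ be the value of $j(x)$ at $T=0$. In Case 1, choose $\alpha$ with $\rv(x-\alpha)\notin\RV(\bar A)$. It suffices to see that $j(x-\alpha)/(x-\alpha)$ is non-constant modulo $\m\HH$. If the value group grows, this quotient is a non-zero power of $1+T$ modulo $\m\HH$. If the residue field grows, $j$ induces an embedding $k_F\to\HH/\m\HH$ under which the residue of $z$ is non-constant. The same then holds for every element of $k_F$ transcendental over $k_{\bar A}$. This proves the claim.

\step{Claim 2.} If $\pi(\gamma)>v(x-\alpha)$ for all $\alpha\in\bar A$, then $n$ in \eqref{slope} is a power of $p$.

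Evaluate at a new element $t$ of value $\gamma+\eta$, where $\eta$ is a positive infinitesimal over $\Gamma_\Omega$, and put $x'=g(t)\in\Omega(t)^h$. Then $v(x'-x)=\pi(\gamma)+n\eta$, so $\Omega(t)^h/\Omega(x')^h$ has ramification index $n$. By the construction of $j$, this extension is generated by an element algebraic over $\bar A(x')$, namely the value of $j(z)$.

Now $\rv(x'-\alpha)=\rv(x-\alpha)$ for all $\alpha\in\bar A$, so the algebraic closure of $\bar A(x')$ has all its leading terms in $\RV(\Omega)$. By Hensel's lemma, the relative algebraic closure of $\bar A(x')$ in $\Omega(x')^h$ has separably closed residue field, and value group divisible by every prime other than $p$. It is Henselian, so all its finite extensions have $p$-power degree. Hence $[\Omega(t)^h:\Omega(x')^h]$ is a power of $p$, and so is its divisor $n$. This proves the claim.

\smallskip
Let $\xi\in\RV(K)$ have value $\delta$ above all the $v(x-\alpha)$. By Claim 1, $\delta=\pi(\gamma)$ for some $\gamma$. Apart from finitely many $\delta$, formula \eqref{slope} applies. As $\RV(K)$ is $p$-divisible, Claim 2 gives $t\in K$ with $\rv(t)^n=\xi/\rv(g_n)$. Take $x'=g(t)$.
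\end{proof}

\begin{lem}\label{measure}
Let $1\to P\to\Pi\to G\to1$ be an exact sequence of profinite groups with $P$ pro-$p$. Let $\Pi_w$ be closed normal subgroups of $\Pi$ with images $R_w$, which decrease as $w$ gets coarser and are trivial for trivial $w$. Let $\mathcal S$ be the space of continuous homomorphic sections $s:G\to\Pi$ with $s(R_w)\subseteq\Pi_w$ for all $w$. Then $\mathcal S$ carries a probability measure that is positive on non-empty open sets.
\end{lem}

\begin{proof}
Let $U$ range over the open subgroups of $P$ that are normal in $\Pi$, and let $\mathcal S_U$ be the analogous set of sections of $\Pi/U$. It is finite because $K$ is bounded, and $\mathcal S=\varprojlim\mathcal S_U$. It suffices to show that the transition maps are onto with fibres of constant size, for then the uniform measures are compatible.

We may consider $U'\subseteq U$ such that $V=U/U'$ is a minimal normal subgroup of $H=\Pi/U'$. Then $V$ is elementary abelian and centralized by $P$, so it is a $G$-module. Let $H_w$ be the image of $\Pi_w$ in $H$, and fix $s\in\mathcal S_U$. If $V\subseteq H_w$, every lift of $s$ satisfies the condition at $w$.

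Otherwise $V\cap H_w=1$, and $H$ is the fibre product of $H/V$ and $H/H_w$ over $H/VH_w$. The lifts of $s$ satisfying the condition at $w$ then correspond to the lifts to $H/H_w$ of the induced map $G/R_w\to H/VH_w$. Such lifts exist by Lemma \ref{prime}(2), and their number is $|Z^1(G/R_w,V)|$. They satisfy the condition at every coarser $w'$ as well, since $VH_{w'}\cap H_w=H_{w'}$. Thus the number of lifts of $s$ in $\mathcal S_{U'}$ is the minimum of $|Z^1(G/R_w,V)|$ over the $w$ with $V\cap H_w=1$. This is positive and independent of $s$.
\end{proof}

\begin{prop}\label{ball}
For $i<\omega_1$, let $X_i\subseteq K$ be definable and prepared by $Z_i$. Suppose that an open ball $B$ meets every $X_i$ and no $Z_i$. Then for each $l<\omega$, some $l$ of the $X_i$ have a common point.
\end{prop}

\begin{proof}
Let $B=\{x:v(x-\beta)>\varepsilon\}$, and pick $x_i\in B\cap X_i$. Let $E\supseteq M$ be a small model over which all these data are defined. As $\Gamma$ is $p$-divisible, it has no least element above $\varepsilon$. So there is $\xi\in\RV(K)$ whose value is greater than $\varepsilon$ and smaller than all elements of $\Gamma_E$ above $\varepsilon$. This value is not in $\Gamma_{\bar E}$, while the exceptional values in Lemma \ref{prepare} lie in $\Gamma_E$. So there are $u_i\in K$ with $\rv(u_i)=\xi$ and $\beta+u_i\in X_i$.

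Put $u=u_0$ and $\Phi=\overline{E(u)}$. Let $\Pi$ be the group of valued field automorphisms of $\Phi$ over $E(u)$ that act on both $\bar E$ and $\RV(\Phi)$ as some element of $G$ does. The map $\Pi\to G$ is onto. Its kernel is the ramification group of $\bar E(u)$, which is pro-$p$. Let $\Pi_w$ consist of the $\tau\in\Pi$ that lie over $R_w$ and satisfy $\tau y/y\in1+\m_w$ for all $y\in\Phi^\times$. Let $\mathcal S$ be as in Lemma \ref{measure}.

Each $s\in\mathcal S$ defines an action of $G$ that makes $\Phi$ an admissible extension of $E$. By Corollary \ref{finite}, it determines a type $q_s$ over $E$, namely the type of the image of $u$ under a realization. The map $s\mapsto q_s$ is continuous, by the second part of that corollary: nearby sections define the same action on the $\Pi$-orbit of a given finite set.

Each set $C_i=\{s:(\beta+x\in X_i)\in q_s\}$ is therefore clopen, and we claim that it is non-empty. Choose compatible $n$-th roots of $u$, and compatible $n$-th roots of $u_i/u$ inside $1+\m$. They give an $\rv$-preserving embedding of $\bar E(u^{1/n}:n\geq1)$ into $\Omega$ over $\bar E$ with $u\mapsto u_i$. Since $\Phi$ is immediate over this field, the embedding extends to an $\rv$-preserving isomorphism $\iota:\Phi\to\overline{E(u_i)}$. The section $\sigma\mapsto\iota^{-1}\sigma\iota$ belongs to $\mathcal S$ and has $\iota$ as a realization. So it lies in $C_i$.

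By Lemma \ref{measure}, infinitely many $C_i$ have measure greater than some fixed $1/n$. Hence some $l$ of them contain a common section $s$. If $x$ realizes $q_s$, then $\beta+x$ lies in the corresponding $X_i$.
\end{proof}

The remaining argument is a variant of the reductions to $\RV$ in \cite[Section 2]{CS} and \cite{Tou}. It applies equally to a bounded Henselian field of equicharacteristic $0$ with arbitrary extra structure on $k$. In that setting $\RV$ is stably embedded with its natural structure, and for each definable $X\subseteq K$ there is a finite non-empty $Z\subseteq K$ such that every open ball avoiding $Z$ is contained in $X$ or disjoint from it on $K$. This is \cite[Proposition 5.1]{Fle}; extra structure is harmless because the relative quantifier elimination is resplendent, see \cite[Section 1]{Tou}. With this meaning of ``prepares'', Proposition \ref{ball} is trivial.

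\begin{prop}\label{reduce}
In either setting, an $\inp$-pattern of depth at least $2$ in $K$ gives one of the same depth in $\RV(K)$.
\end{prop}

\begin{proof}
Let $(X_{r,i})$ be a pattern, with rows indexed by $i\in\mathbb Z\cup\{\pm\infty\}$. Let $Z_{r,i}$ prepare $X_{r,i}$. Since $\Omega=K\bar M$, the elements of $Z_{r,i}$ are coded by tuples from $K$. By Ramsey's theorem and compactness, we may include these tuples in the parameters and assume that the rows are mutually indiscernible over $M$.

Call an open ball \emph{good} for $(r,i)$ if it meets $X_{r,i}$ and avoids $Z_{r,i}$. By Proposition \ref{ball} and compactness, in a definable family of balls each ball is good for a bounded number of indices in row $r$.

Fix a finite set of at least two rows, and a point $x$ in all the corresponding $X_{r,0}$. Let $S$ be the union of the sets $Z_{r,\pm\infty}$ for these rows. The rows, restricted to $\mathbb Z$, are mutually indiscernible over $S$, so $x\notin S$. Let $\beta\in S$ be closest to $x$. The ball $B=\{y:\rv(y-\beta)=\rv(x-\beta)\}$ avoids $S$.

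We claim that $B$ is good for every $(r,0)$. Suppose that it contains some $\alpha\in Z_{r,0}$, and let $r'\neq r$. As $B$ is definable from $\alpha$ and $\beta$, row $r'$ restricted to $\mathbb Z$ is indiscernible over $B$. If $B$ contained some $\alpha'_0\in Z_{r',0}$, it would contain all the corresponding $\alpha'_i$, $i\in\mathbb Z$. An indiscernible sequence in a valued field is pseudo-convergent in one direction or has constant distances \cite[Section 2]{CS}. So $B$ would contain $\alpha'_\infty$ or $\alpha'_{-\infty}$, which is impossible. Thus $B$ is good for $(r',0)$, and hence for all $(r',i)$ with $i\in\mathbb Z$. This contradiction proves the claim.

By indiscernibility, each path through these rows, with indices in $\mathbb Z$, has a good ball of the form $\rv(y-\beta)=\text{constant}$. Given finitely many paths, choose a point of $K$ in each of their balls, and let $b$ be one of these points closest to $\beta$. Each of the balls that does not contain $b$ has the form $\rv(y-b)=\xi$ with $\xi\in\RV(K)$. Only one of the balls contains $b$, and we avoid it by deleting a bounded number of indices from one row.

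By indiscernibility and compactness, there is therefore $b\in K$ such that the formulas ``the ball $\rv(y-b)=\xi$ is good for $(r,i)$'', taken over all the rows, form an $\inp$-pattern in the variable $\xi$.
\end{proof}

To pass from $\RV$ to $k$ we use two known results.

\begin{fact}\label{known}
\begin{enumerate}
\item If $k^\times/(k^\times)^n$ is finite for all $n\geq1$, then the sequence $1\to k^\times\to\RV\to\Gamma\to0$, with arbitrary extra structure on $k$ and on $\Gamma$ separately, has burden $\max\{\bdn(k),\bdn(\Gamma)\}$. See \cite[Section 2]{Tou}, and \cite[Section 4]{CS} for burden $1$.
\item An ordered abelian group with $\Gamma/n\Gamma$ finite for all $n\geq1$ is dp-minimal \cite{JSW}. It remains so when convex subgroups are named, since these are externally definable \cite{OU}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{burden}]
The inequality $\ge$ is clear. As $K$ is perfect and bounded, $K^\times/(K^\times)^n$ is finite for all $n$, and hence so are $k^\times/(k^\times)^n$ and $\Gamma/n\Gamma$. Proposition \ref{reduce}, Theorem \ref{qe} and Fact \ref{known} now give the result under the assumptions of Section \ref{sec:qe}, which hold whenever $\ch K>0$. They also give the upper bound in equicharacteristic $0$, with any extra structure on $k$, recovering a case of Touchard's formula.

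In mixed characteristic, let $w$ be the finest coarsening of $v$ of residue characteristic $0$. Its residue field $K_0$ is bounded and carries an induced Henselian valuation $\bar v$. The valuation $v$ is definable in $(K,w)$ once $K_0$ is enriched by $\bar v$. So $\bdn(K,v)\le\max\{1,\bdn(K_0,\bar v)\}$ by the equicharacteristic $0$ case. By Lemma \ref{mixed}, either $(K_0,\bar v)$ satisfies the assumptions of Section \ref{sec:qe}, or it has value group $\mathbb Z$ and finite residue field. In the latter case it is dp-minimal \cite{Joh23}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $(K,v)$ is $\inp$-minimal, so is its residue field, and Theorem \ref{bounded} applies to $K$. The converse is Theorem \ref{burden}, the case of a trivial valuation being obvious.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tame}]
Only the ``if'' direction needs proof. The field $k$ is bounded by Theorem \ref{bounded}, and $\Gamma/n\Gamma$ is finite for all $n$ by \cite[Lemma 3.2]{Sim}. So $K$ has finitely many unramified extensions $E$ of each degree, and $E^\times/(E^\times)^e$ is finite for $e$ prime to the residue characteristic. Every finite extension of a tame field is obtained from an unramified one by adjoining $e$-th roots, with $e$ dividing the degree and prime to the residue characteristic. Hence $K$ is bounded. Tame fields are perfect, so Theorem \ref{main} applies.
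\end{proof}

\begin{proof}[Proof of Corollary \ref{defect}]
Let $\sigma\ne1$ belong to the wild inertia group of $\mathbb F_p((t))$, and let $K$ be its fixed field in the algebraic closure. Then $K$ is perfect and Henselian, with absolute Galois group $\mathbb Z_p$, value group $\mathbb Q$ and algebraically closed residue field. It is $\inp$-minimal by Theorem \ref{main}, and its extension of degree $p$ is Galois and immediate.
\end{proof}

\subsection*{Remarks and questions}

Theorem \ref{main} reduces the classification of $\inp$-minimal Henselian valued fields to that of their residue fields. For higher burden, boundedness is no longer necessary, and Section \ref{sec:qe} uses it throughout. In particular, the following part of \cite[Conjecture 5.4]{AB} is not settled here.

\begin{problem}
Is a tame valued field $\NTP$ whenever its residue field is $\NTP$, without any boundedness assumption?
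\end{problem}

\end{document}
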